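# One can hear a generic analytic toric Kähler manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abreu asked whether the Laplace spectrum of a toric Kähler manifold determines its moment polytope. We show that it does within a generic class of real-analytic metrics, in every dimension and for every Delzant polytope. Within this class the spectrum also determines the metric. Only the eigenvalues of the Laplacian on functions are used.

## 1. Introduction

A toric Kähler manifold is a compact connected Kähler manifold $M$ of complex dimension $n$ with an effective holomorphic Hamiltonian action of $\mathbb T=\mathbb R^n/2\pi\mathbb Z^n$. The image of its moment map $x$ is a Delzant polytope $P$. Abreu [1] asked whether the Laplace spectrum determines $P$. This can hold only up to *integral affine maps* $x\mapsto Ax+b$, with $A\in GL(n,\mathbb Z)$ and $b\in\mathbb R^n$. For $n=1$ the area answers the question, so we assume $n\ge2$.

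### Previous results

Most previous work uses the *equivariant* spectrum, which also records the weights of $\mathbb T$ on each eigenspace.

- Dryden, Guillemin and Sena-Dias [6] treated generic polygons with at most two pairs of parallel sides. They recovered the polygon, up to translation and two choices, from the equivariant spectrum and the spectrum of the real locus.
- In [7, 8] they recovered polytopes with no parallel facets and no subpolytopes from the equivariant spectrum. In [7] they asked whether it determines the metric, and considered a positive answer unlikely.
- Metrics have been recovered when they depend on one variable. Certain surfaces of revolution are determined by the ordinary spectrum (Brüning–Heintze [3], Zelditch [16]). The $U(n)$-invariant toric metrics on $\mathbb{CP}^n$ are determined by the equivariant spectrum (Reis–Sena-Dias [15]).
- For the ordinary spectrum and $n\geq 2$, the results I know characterize special metrics, notably the Fubini–Study metric (Legendre–Sena-Dias [13], Liu–Xu [14]).

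### New results

Write $P=\{\ell_i\ge0\}$, with $d\ell_i$ primitive and integral. By Guillemin [10] and Abreu [1], the toric Kähler metrics are given in action-angle coordinates by

$$g_w=u''(dx,dx)+(u'')^{-1}(d\theta,d\theta),\qquad u=\tfrac12\sum\ell_i\log\ell_i+w .$$

Here $w\in C^\infty(P)$ is *admissible*: the Hessian $u''$ is positive definite inside $P$, and $\det u''\prod\ell_i$ extends to a positive function on $P$. We call $g_w$ *analytic* if $w$ is real-analytic near $P$.

A *closed geodesic* is a nonconstant geodesic $\mathbb R/\mathbb Z\to M$, possibly an iterate. The conjugation $\theta\mapsto-\theta$ is an isometry, so $\mathsf G=O(2)\times(\mathbb T\rtimes\mathbb Z_2)$ acts on closed geodesics. A periodic Jacobi field is *trivial* if it is tangent to the $\mathsf G$-orbit.

Over each edge of $P$ lies a totally geodesic sphere of revolution. An *equator* is a $\mathbb T$-orbit in such a sphere that is a geodesic, traversed once. Every edge has one, namely a longest orbit. Choose integral affine coordinates $(q,y_1,\dots,y_{n-1})$ centred at the image of an equator, with $P=\{y_j\ge0\}$ near the origin. Then

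$$u=\tfrac12\sum y_j\log y_j+f(q,y)$$

with $f$ smooth, and the geodesic condition is $f_{qqq}(0)=0$.

**Definition.** A toric Kähler metric is *general* if the following hold.

- **(G1)** Every periodic Jacobi field along a closed geodesic is trivial.
- **(G2)** Closed geodesics of equal length lie in one $\mathsf G$-orbit.
- **(G3)** At each equator, the Taylor coefficients of $f$ of order at least two, other than that of $q^3$, are algebraically independent over $\mathbb Q$.

Condition (G3) does not depend on the coordinates, since changing them acts on these coefficients by invertible rational linear maps.

**Theorem A.** *Let $M$ and $\tilde M$ be toric Kähler manifolds with general analytic metrics. If their Laplacians on functions have the same eigenvalues, with multiplicity, then an integral affine map carries $P$ to $\tilde P$. Moreover $M$ and $\tilde M$ are holomorphically isometric, equivariantly up to an automorphism of $\mathbb T$.*

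For $r>0$, let $\mathcal B_r$ be the completion of the real polynomials in the supremum norm on the complex $r$-neighbourhood of $P$. Every analytic $w$ lies in some $\mathcal B_r$. The admissible elements form a nonempty open set $\mathcal U\subset\mathcal B_r$. Call a set *thin* if it lies in a countable union of zero sets of nonzero analytic functions on connected open subsets of $\mathcal U$. Thin sets are meagre.

**Theorem B.** *For every Delzant polytope and every $r>0$, the metric $g_w$ is general for all $w\in\mathcal U$ outside a thin set.*

In particular, on every symplectic toric manifold the metrics covered by Theorem A are $C^\infty$-dense among toric Kähler metrics.

As in Zelditch's theorem [16], both metrics must belong to the class. Abreu's question for arbitrary smooth metrics remains open. For general smooth metrics, our proof still recovers the Taylor series of $f$, modulo affine terms, at every equator.

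### Method

The spectrum determines the Birkhoff normal form at an equator, by work of Guillemin and Zelditch (§2). The main task is to invert this normal form (§§3–4). Odd Taylor coefficients are detected through their interaction with cubic terms, as in Colin de Verdière–Guillemin [4].

Several ambiguities remain, including the integer parts of the rotation numbers. We remove them by comparing the linear spaces in which the high-order terms of the normal form can vary. This idea is borrowed from generic Torelli theorems [5].

Theorem B (§5) is an analogue of the bumpy metric theorem of Abraham and Anosov [2]. It needs its own proof because only invariant Kähler perturbations are allowed.

## 2. From the spectrum to a normal form

We use two published results.

**The trace formula** (Duistermaat–Guillemin [9]). For $t>0$, the distribution $\operatorname{Tr}e^{-it\sqrt\Delta}$ is smooth away from the lengths of closed geodesics. Suppose that the fixed set of the time-$L$ geodesic flow on the unit sphere bundle is clean. Then each $m$-dimensional component contributes a singularity at $L$ whose Fourier transform has exact order $(m-1)/2$. The phase of its leading coefficient depends only on $m$ and the Morse index.

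**Spectral invariance of the normal form** (Guillemin [11], Zelditch [17, Theorem II]; see also [12]). Consider primitive closed geodesics of the same length $L$ in two isospectral manifolds. Assume for each that:

- the only closed geodesics with length in $L\mathbb N$ are its iterates and their reverses;
- its Floquet multipliers $\rho_a^{\pm1}$ satisfy no nontrivial relation $\prod\rho_a^{m_a}=1$ with $m_a\in\mathbb Z$.

Then the two Poincaré maps have the same Birkhoff normal form.

We need this conclusion only over $\mathbb C$. In formal complex symplectic coordinates, the Poincaré map is the time-one flow of a power series, without constant term, in quadratic actions with $2\pi$-periodic flows. The two series agree up to a signed permutation of the actions and the addition of a linear form with coefficients in $2\pi\mathbb Z$.

Now let $M$ be general. By (G1), the lengths form a discrete set and the fixed sets are clean. By (G2), each fixed set is a single $\mathsf G$-orbit. Its components have the same dimension and index, so their contributions do not cancel. Hence the spectrum determines every length and the dimension of the corresponding orbit.

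The torus fixes no nonzero tangent vector. So this dimension is one exactly when the geodesic runs along a one-dimensional $\mathbb T$-orbit, that is, when it is an iterate of an equator.

Let $\tilde M$ be general and isospectral to $M$. By Weyl's law it has the same dimension. If $M$ has an equator of length $L$, then $\tilde M$ has an iterated equator of length $L$. This geodesic is primitive: otherwise some $L/k$ with $k\geq 2$ would be a length in $M$, contradicting (G2). The condition on the multipliers is checked in §3.1. Thus these two equators have the same normal form.

## 3. The normal form at an equator

### 3.1 The Hamiltonian

Discard the affine part of $f$ and complete the square:

$$f=\tfrac12\hat q^{\,2}+\phi(\hat q,y),\qquad \hat q=\lambda\Big(q+\sum\mu_jy_j\Big),\qquad \lambda=2\pi/L .$$

From now on write $q$ for $\hat q$. Decompose the Taylor series as $\phi=\sum_{d\ge1}\phi_d$, where $\phi_d=\phi_d^{\rm ev}+\phi_d^{\rm odd}+\phi_d^{\rm tr}$ is a combination of the monomials

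$$q^{2a+2}y^\nu,\quad q^{2a+1}y^\nu\quad(a+|\nu|=d),\qquad y^\nu\quad(|\nu|=d).$$

We call these *even*, *odd* and *transverse*. Our normalizations give

$$\phi_1=\tfrac1{12}\omega_0^2q^4+\sum\omega_j^2q^2y_j .$$

The numbers $\omega_0,\omega_j$ are real or imaginary, and either square root may be chosen. By (G3), the numbers $\lambda,\mu_j$ and the coefficients of $\phi_1,\phi_2,\dots$ are algebraically independent.

Put $z_j=\sqrt{2y_j}\,e^{i\theta_j}$. Let $p$ and $\eta_j$ be the momenta conjugate to $q$ and $z_j$, and write $\bar z_j\eta_j=V_j+i\alpha_j$. Let $k_0$ be the momentum of the angle along the equator, and put $k=\lambda(k_0+\sum\mu_j\alpha_j)$. Inverting $u''$ gives the cometric

$$\mathcal H=k^2+p^2+\sum|\eta_j|^2+\phi''(\mathbf a,\mathbf a)-\big[\phi''(1+D\phi'')^{-1}\big](V,V),\tag{1}$$

where $\mathbf a=(k,\alpha_1,\alpha_2,\dots)$, $V=(p,V_1,V_2,\dots)$ and $D=\operatorname{diag}(1,2y_1,2y_2,\dots)$.

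Solve $\mathcal H=1$ as $k=1-K(q,p,z,\eta)$. The Poincaré map is the time-$2\pi$ flow of $-k_0$. Equivalently, it is the time-one flow of $LK+2\pi\sum\mu_j\alpha_j$.

Expand $K=K_2+K_3+\cdots$ in homogeneous terms. Then

$$K_2=\tfrac12(p^2+\omega_0^2q^2)+\tfrac12\sum(|\eta_j|^2+\omega_j^2|z_j|^2)=:\omega_0I+\sum\omega_jN_j,$$

$$K_3=c_0q^3+q\sum(c_jy_j+2\omega_j^2\alpha_j).$$

Here $c_0/10$ and $c_j/3$ are the coefficients of $q^5$ and $q^3y_j$ in $\phi_2$. In particular $c_j\neq0$.

The functions $y_j,\alpha_j,V_j$ have degree two. Counting degrees in (1) shows that, for $d\geq2$, the term $\phi_d$ does not affect $K$ below degree $2d-1$. Its contributions to $K_{2d-1}$ and $K_{2d}$ are respectively

$$F_d=\tfrac12\partial_q^2\phi_d^{\rm odd},$$

$$H_d=\tfrac12\partial_q^2\phi_d^{\rm ev}+\sum_j\alpha_j\partial_q\partial_j\phi_d^{\rm odd}+\tfrac12\sum_{i,j}(\alpha_i\alpha_j-V_iV_j)\partial_i\partial_j\phi_d^{\rm tr}.$$

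Since $K$ commutes with every $\alpha_j$, it can be normalized by transformations preserving the $\alpha_j$. Write its normal form as $K_2+\sum_{d\ge2}B_d(I,N,\alpha)$, with $B_d$ homogeneous of degree $d$. The Poincaré map then has normal form

$$L\Big(\omega_0I+\sum\omega_jN_j+\sum_{d\geq2}B_d\Big)+2\pi\sum\mu_j\alpha_j\tag{2}$$

in the actions $I$ and $I_j^\pm=(N_j\pm\alpha_j)/2$. Its rotation numbers $\omega_0/\lambda$ and $\omega_j/\lambda\pm\mu_j$ are algebraically independent. This verifies the condition on multipliers in §2.

Let $F_\kappa$ denote the Fourier coefficients of a function $F$ in the angles conjugate to $(I,N)$, and let $\langle F\rangle$ be its mean. Put

$$\mathsf b(F,F^*)=-\sum_{\kappa\ne0}\frac{\kappa\cdot\partial_{(I,N)}(F_\kappa F^*_{-\kappa})}{\kappa\cdot\omega}.$$

The standard second-order averaging correction for a perturbation $F$ is $\frac12\mathsf b(F,F)$. Therefore

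$$B_d=\mathcal L_d(\phi_d)+R_d,\qquad \mathcal L_d(\phi_d)=\langle H_d\rangle+\mathsf b(F_d,K_3).\tag{3}$$

For $d\ge3$, the remainder $R_d$ is polynomial in the coefficients of $\phi_2,\dots,\phi_{d-1}$ and rational in $\omega$.

The remainder $R_2$ depends only on $\omega$ and $\phi_2^{\rm odd}$, and is even under $\alpha\mapsto-\alpha$. Indeed, it is the mean of the contribution of $\phi_1$ to $K_4$, plus

$$\tfrac12\mathsf b(K_3-F_2,K_3-F_2)-\tfrac12\mathsf b(F_2,F_2).$$

### 3.2 The linear map $\mathcal L_d$

All the formulas below are rational in $\omega$, so we may derive them for positive frequencies. Along the flow of $K_2$,

$$2\omega_jy_j=N_j+\sqrt{N_j^2-\alpha_j^2}\,\cos\psi_j,\qquad V_j=-\sqrt{N_j^2-\alpha_j^2}\,\sin\psi_j,$$

where $\psi_j$ is twice the angle conjugate to $N_j$. Dropping the index $j$, set

$$\Pi_m=\langle(2\omega y)^m\rangle=\sum_{i=0}^m\binom mi^2(I^+)^i(I^-)^{m-i}.$$

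These are homogenized Legendre polynomials in $(N,\alpha)$. They satisfy

$$m\Pi_m=(2m-1)N\Pi_{m-1}-(m-1)\alpha^2\Pi_{m-2},\qquad \partial_N(\Pi_{m+1}-N\Pi_m)=m\Pi_m.\tag{4}$$

The three polynomials $\Pi_m$, $\alpha\Pi_{m-1}$, $N\Pi_{m-1}$ have the form

$$\sum_iQ(i)\binom mi^2(I^+)^i(I^-)^{m-i},\qquad\deg Q\le2,\tag{5}$$

with $Q=1$, $(2i-m)/m$ and $(i^2+(m-i)^2)/m^2$ respectively. They are linearly independent for $m\ge2$.

Write $\Pi_\nu=\prod_j\Pi_{\nu_j}(N_j,\alpha_j)$. Let $\mathcal A_d$ be the space with basis $I^a\Pi_\nu$, $a+|\nu|=d$, and let $e_j$ denote the unit multi-indices.

**Even monomials.** The map $\mathcal L_d$ sends $q^{2a+2}y^\nu$ to a nonzero multiple of $I^a\Pi_\nu$.

**Transverse monomials.** By the first identity in (4), $y^\nu$ is sent to a nonzero multiple of

$$Z_\nu=\sum_{i\ne j}\omega_i\omega_j\nu_i\nu_j\,\alpha_i\alpha_j\Pi_{\nu-e_i-e_j}+\sum_j\omega_j^2\nu_j\big(2\nu_jN_j\Pi_{\nu-e_j}-(\nu_j+1)\Pi_\nu\big).$$

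**Odd monomials.** Put $F=q^{2a-1}y^\nu$ and $A=\langle q^{2a}\rangle$, which is a nonzero multiple of $I^a$. Then $\mathsf b(F,q^3)\in\mathcal A_d$, and

$$\mathsf b(F,q\alpha_j)=-\frac{\partial_IA}{\omega_0}\langle y^\nu\rangle\alpha_j,$$

$$\mathsf b(F,qy_j)=-\frac{\partial_IA}{\omega_0}\langle y^\nu\rangle\langle y_j\rangle-\frac{\omega_0\partial_I-4\omega_j\partial_{N_j}}{\omega_0^2-4\omega_j^2}\Big[A\big(\langle y^\nu y_j\rangle-\langle y^\nu\rangle\langle y_j\rangle\big)\Big].$$

In the last formula, the first term comes from $\kappa=(\pm1,0)$ and the second from $\kappa=(\pm1,\pm2e_j)$. By (4), the $\partial_{N_j}$ term lies in $\mathcal A_d$. So does $(\partial_IA)\langle y^\nu y_j\rangle$. Collecting the other terms, $q^{2a+1}y^\nu$ is sent, modulo $\mathcal A_d$, to a nonzero multiple of

$$O_{a\nu}=I^a\sum_j\omega_j\nu_j\alpha_j\Pi_{\nu-e_j}+a^2I^{a-1}\Pi_\nu\sum_j\Big(\chi_jN_j-\frac{\omega_j^2}{\omega_0}\alpha_j\Big),$$

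where

$$\chi_j=\frac{c_j\omega_j}{\omega_0(\omega_0^2-4\omega_j^2)}\ne0 .$$

The image $W_d$ of $\mathcal L_d$ is therefore spanned by $\mathcal A_d$, the $Z_\nu$ and the $O_{a\nu}$. We examine it in two ways.

*The odd part.* The space $\mathcal A_d$ and the $Z_\nu$ are even under $\alpha\mapsto-\alpha$. The odd part of $\sum s_{a\nu}O_{a\nu}$ is

$$\sum_j\sum_{a\ge1,\,\nu}\omega_j\Big((\nu_j+1)s_{a-1,\nu+e_j}-a^2\frac{\omega_j}{\omega_0}s_{a\nu}\Big)\,\alpha_jI^{a-1}\Pi_\nu.\tag{6}$$

The polynomials $\alpha_jI^{a-1}\Pi_\nu$ are linearly independent.

*Restriction to the pair $j$.* Set $N_i=\alpha_i=0$ for all $i\ne j$, and work modulo $\mathcal A_d$ and $N_j\Pi_{d-1}$. This kills every $Z_\nu$, and every $O_{a\nu}$ with $\nu\neq(d-a)e_j$. Put

$$\mathsf u_a=I^a\alpha_j\Pi_{d-1-a},\qquad \mathsf t_a=I^aN_j\Pi_{d-1-a}.$$

In the quotient, $\mathsf t_0=\mathsf t_{d-1}=0$, while $\mathsf u_0,\dots,\mathsf u_{d-1},\mathsf t_1,\dots,\mathsf t_{d-2}$ are independent. The element $O_{a,(d-a)e_j}$ becomes

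$$O_a=(d-a)\,\omega_j\mathsf u_a-a^2\frac{\omega_j^2}{\omega_0}\mathsf u_{a-1}+a^2\chi_j\mathsf t_{a-1}.\tag{7}$$

**Lemma 1.** *For $d\ge3$ the map $\mathcal L_d$ is injective. The coefficients of $\phi_2$ are rational functions of $\omega$, $c_1$ and the coefficients of $B_2$.*

*Proof.* Suppose $\sum z_\nu Z_\nu\in\mathcal A_d$ with $d\geq 2$. The part odd in both $\alpha_i$ and $\alpha_j$ shows that $z_\nu=0$ unless $\nu$ is a multiple of a unit multi-index. The remaining $z_{de_j}$ vanish because $N\Pi_{d-1}$ is not a multiple of $\Pi_d$. So $\mathcal L_d$ is injective on the span of the even and transverse monomials.

Now let $d\geq3$, and suppose $\sum s_{a\nu}O_{a\nu}$ lies in the span of $\mathcal A_d$ and the $Z_\nu$. By (6), each $s_{a\nu}$ is $s_{d0}$ times a nonzero constant. By (7), the coefficient of $\mathsf t_1$ gives $s_{2,(d-2)e_1}=0$. Hence all $s_{a\nu}$ vanish, which proves injectivity.

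For $d=2$, the odd part of $B_2$ has the form (6). There the $s_{a\nu}$ are the coefficients of $\phi_2^{\rm odd}$ times known nonzero factors. The value of $c_1$ gives $s_{1,e_1}$, and (6) then gives $s_{20}$ and all the others. This determines $R_2$, and the first paragraph determines the rest of $\phi_2$. ∎

## 4. Proof of Theorem A

Take equators of $M$ and $\tilde M$ of the same length, as in §2. Then $\tilde\lambda=\lambda$. After identifying the actions by a signed permutation, $B_d=\tilde B_d$ for all $d\ge2$, and the linear terms of (2) agree modulo $2\pi\mathbb Z$.

**Step 1: $W_d\subset\tilde W_d$ for large $d$.** Let $\Bbbk_d\subset\mathbb C$ be the algebraic closure of the field generated by $\lambda$, the $\mu_j$ and the coefficients of $\phi_1,\dots,\phi_d$. The linear terms show that the frequencies $\tilde\omega$ lie in $\Bbbk_1$. By (3), Lemma 1 and induction, the coefficients of $\tilde\phi_d$ lie in $\Bbbk_d(\tilde c_1)$.

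The number $\tilde c_1$ either belongs to some $\Bbbk_d$ or is transcendental over all of them. In both cases, for all large $d$, the coefficients of $\phi_d$ are algebraically independent over $\Bbbk=\Bbbk_{d-1}(\tilde c_1)$.

The objects $\mathcal L_d$, $R_d$, $\tilde R_d$ and $\tilde W_d$ are defined over $\Bbbk$. Let $\Lambda$ be a linear functional over $\Bbbk$ that annihilates $\tilde W_d$. By (3),

$$\Lambda\mathcal L_d(\phi_d)=\Lambda(\tilde R_d-R_d)\in\Bbbk .$$

Algebraic independence forces $\Lambda\mathcal L_d=0$. Hence $W_d\subset\tilde W_d$. Fix such a $d\geq\max(6,n)$.

**Step 2: the signed permutation.** Take an element of $\tilde W_d$ and set all actions except one pair $\tilde I_j^\pm$ equal to zero. The result has the form (5) with $m=d$. A nonzero quadratic $Q$ cannot vanish at $d$ integers, and it cannot alternate in sign on $0,\dots,d$.

Applied to $I^d\in W_d$, this shows that $I=\pm\tilde I$. Applied to $\Pi_{de_j}\in W_d$, it shows that $I_j^+$ and $I_j^-$ correspond to the two members of a single pair, with a common sign.

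Changing the sign of $\tilde\omega_0$ or $\tilde\omega_j$ changes the sign of $\tilde I$ or $\tilde N_j$. After relabelling and choosing these square roots suitably, we therefore have

$$\tilde I=I,\qquad\tilde N_j=N_j,\qquad\tilde\alpha_j=\epsilon_j\alpha_j,\qquad\epsilon_j=\pm1 .$$

The linear terms now give

$$\frac{\tilde\omega_0-\omega_0}{\lambda}\in\mathbb Z,\qquad\frac{\tilde\omega_j-\omega_j}{\lambda}\pm(\epsilon_j\tilde\mu_j-\mu_j)\in\mathbb Z.\tag{8}$$

**Step 3: the frequencies and the $c_j$.** Restrict to the pair $j$. By Step 1, $O_3$ is a linear combination of $\tilde O_0,\dots,\tilde O_d$. The coefficients of $\mathsf t_1,\dots,\mathsf t_{d-2}$ in (7) show that only $\tilde O_0,\tilde O_1,\tilde O_3,\tilde O_d$ can occur.

Of these, only $\tilde O_3$ involves $\mathsf u_3$, $\mathsf u_2$ or $\mathsf t_2$. So the triples

$$\Big(\omega_j,\ \frac{\omega_j^2}{\omega_0},\ \chi_j\Big)\quad\text{and}\quad\Big(\epsilon_j\tilde\omega_j,\ \epsilon_j\frac{\tilde\omega_j^2}{\tilde\omega_0},\ \tilde\chi_j\Big)$$

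are proportional. In particular $\omega_j/\omega_0=\tilde\omega_j/\tilde\omega_0$.

By (8), $\tilde\omega=\omega+\lambda r$ for a rational vector $r$. Hence $\omega_jr_0=\omega_0r_j$, which forces $r=0$. We conclude that

$$\tilde\omega=\omega,\qquad\tilde c_j=\epsilon_jc_j,\qquad\epsilon_j\tilde\mu_j-\mu_j\in\mathbb Z .$$

**Step 4: the signs $\epsilon_j$ are equal.** There is nothing to prove if $n=2$. Otherwise choose $\nu$ with $|\nu|=d$ and every $\nu_j>0$. Write $O_{0\nu}\equiv\sum s_{a\rho}\tilde O_{a\rho}$ modulo $\mathcal A_d$ and the $\tilde Z_\rho$.

The terms of (6) with $a\geq2$ must vanish. So each $s_{a\rho}$ with $a\ge1$ is $s_{d0}$ times a nonzero constant. Restriction to one pair kills $O_{0\nu}$, and the coefficient of $\mathsf t_1$ then shows that all these $s_{a\rho}$ vanish. The remaining terms of (6) give $\epsilon_js_{0\nu}=1$ for every $j$.

Replacing $\tilde q$ by $-\tilde q$ changes the signs of $\tilde\mu_j$ and $\tilde c_j$. By (1), it composes $\tilde K$ with the symplectic map $(q,p,z,\eta)\mapsto(-q,-p,\bar z,\bar\eta)$, and so reverses every $\epsilon_j$. We may therefore assume that all $\epsilon_j=1$. An integral shear of the original coordinates then makes $\tilde\mu=\mu$ without changing $\tilde\phi$.

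**Step 5: conclusion.** We now have $\tilde\omega=\omega$, $\tilde c_1=c_1$ and $\tilde B_d=B_d$ for all $d$. Lemma 1 and (3) give $\tilde\phi_d=\phi_d$ by induction. So $f$ and $\tilde f$ have the same Taylor series, modulo affine terms, in suitable integral affine coordinates.

Identify these coordinates and subtract the affine terms. By analyticity, $u=\tilde u$ on the nonempty convex set $\operatorname{int}P\cap\operatorname{int}\tilde P$. The gradient of $u$ blows up exactly at $\partial P$, and that of $\tilde u$ exactly at $\partial\tilde P$. So a ray starting in the intersection leaves both polytopes at the same point.

Hence $P=\tilde P$ and $u=\tilde u$. The induced equivariant symplectomorphism is an isometry, and is therefore holomorphic. ∎

## 5. Proof of Theorem B

All the metrics $g_w$ live on one manifold $M$. Formula (1) and its analogues at the other faces show that they depend analytically on $w\in\mathcal U$ and on the point of $M$.

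### 5.1 A selection lemma

**Lemma 2.** *Let $N$ be a finite-dimensional analytic manifold. Let $Z$ be a subset of an open set in $\mathcal U\times N$, defined locally by finitely many analytic equations. Then either the projection of $Z$ to $\mathcal U$ is thin, or $Z$ contains the graph of an analytic map on a nonempty open subset of $\mathcal U$.*

*Proof.* Since $\mathcal B_r$ is separable, we may work in a product of balls, with $Z=\{h=0\}$ for a single function $h$. We use induction on $\dim N$. The case of dimension zero is clear.

The parameters $w$ with $h(w,\cdot)\equiv0$ are handled by applying that case to $h(\cdot,z_0)$, for a fixed $z_0$. At any other point of $Z$, some derivative $\partial_z^\kappa h$ vanishes while its $z$-gradient does not. By the implicit function theorem, these points lie on countably many analytic graphs, each expressing one coordinate of $z$ in terms of $w$ and the others. Apply the induction hypothesis on each graph. ∎

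It therefore suffices to rule out analytic families of counterexamples to (G1)–(G3) over open subsets of $\mathcal U$.

### 5.2 Closed geodesics

For a loop $c$, let $x(t)$ be its moment image and put $\alpha_i(t)=g_w(\dot c,\partial_{\theta_i})$. The derivative of its energy $E_w(c)=\int|\dot c|^2dt$ in the direction $v\in\mathcal B_r$ is

$$\Psi_c(v)=\int\big[v''(\dot x,\dot x)-v''(\alpha,\alpha)\big]dt .$$

Polynomials are dense in $C^\infty(P)$. So the linear identities for $\Psi$ obtained below hold for all smooth $v$.

For a covector $\zeta$, we always write $s=\zeta\cdot x$ and $a=\zeta\cdot\alpha$. If $v$ is a function of $s$ with second derivative $\varphi$, then

$$\Psi_c(v)=\int\varphi(s)(\dot s^2-a^2)\,dt .\tag{9}$$

Let $\gamma$ be a closed geodesic, and let $F$ be the smallest face containing $x(t)$. By analyticity, $x(t)$ is interior to $F$ except at finitely many times. The vector $\alpha$ is constant and parallel to $F$. Writing $G$ for the Hessian of $u|_F$, we have

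$$\dot\theta=G\alpha,\qquad|\dot\gamma|^2=G(\dot x,\dot x)+G(\alpha,\alpha).\tag{10}$$

In particular $\alpha\ne0$ if $x$ is constant. Let $\Gamma\subset\mathsf G$ be the stabilizer of $\gamma$. We record four facts.

**(a)** Up to $\mathbb T\rtimes\mathbb Z_2$, the geodesic is determined by $\pm\alpha$ and one value of $(x,\dot x)$ interior to $F$. By (10), two arcs of $x$ with the same image have the same velocity up to sign, so they are related by $\Gamma$. If $x$ is nonconstant, analyticity shows that all but finitely many points of the curve have a single $\Gamma$-orbit of preimages.

**(b)** Suppose $x$ is nonconstant and $\dot x(t_0)=0$. We call $t_0$ a *turning point*. Then $\dot\gamma(t_0)$ is the sum of a vector tangent to the $\mathbb T$-orbit and a vector normal to the stratum through $\gamma(t_0)$. Conjugation followed by a suitable torus element reverses this vector. So $\Gamma$ contains an element reflecting time about $t_0$.

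Also $\ddot x(t_0)\neq0$. If the normal component is nonzero, some $\ell_i$ has positive second derivative. Otherwise $x(t_0)$ is interior to $F$, and $\ddot x(t_0)=0$ would make it an equilibrium. Thus $x$ is either an immersed closed curve or runs back and forth along an arc.

**(c)** Suppose $x$ is nonconstant. For almost every $\zeta$, the function $s$ is Morse, by Sard's theorem and (b), and $a\ne0$ unless $\alpha=0$.

Suppose also that $x$ is not contained in a line. The turning points have at most two images, so they do not span the convex hull of the curve. Hence, for $\zeta$ in some nonempty open set, the global maxima of $s$ are nondegenerate and form the $\Gamma$-orbit of a time $t(\zeta)$ with $\dot x\neq0$. The map $\zeta\mapsto t(\zeta)$ is a submersion, and its fibres are open in the hyperplanes $\dot x(t)^\perp$.

**(d)** A periodic Jacobi field splits into Jacobi fields tangent and normal to the totally geodesic submanifold $x^{-1}(F)$. For a tangent field $J$, let $X(t)$ and $\beta$ be the induced variations of $x$ and $\alpha$. The vector $\beta$ is constant. Write $S=\zeta\cdot X$ and $b=\zeta\cdot\beta$.

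*If $\beta=0$ and $X=h\dot x$ on an interval, then $J$ is trivial.* Indeed, a periodic Jacobi field does not change the speed, so (10) gives $\dot h\,G(\dot x,\dot x)=0$. After subtracting a constant multiple of $\dot\gamma$ we have $X=0$. The variation of $\theta$ is then constant, by (10).

### 5.3 Condition (G2)

Suppose $\gamma_w$ and $\tilde\gamma_w$ are analytic families of closed geodesics with equal lengths. Differentiating their energies gives $\Psi_\gamma=\Psi_{\tilde\gamma}$. Lying in different $\mathsf G$-orbits is an open condition. So Lemma 2 and the next lemma show that (G2) fails only on a thin set.

**Lemma 3.** *Closed geodesics of equal length with $\Psi_\gamma=\Psi_{\tilde\gamma}$ lie in one $\mathsf G$-orbit.*

*Proof.* By (9), the push-forward of $(\dot s^2-a^2)dt$ under $s$ is the same for both geodesics. It is nonnegative exactly when $a=0$, so $\alpha$ and $\tilde\alpha$ span the same subspace. For almost every $\zeta$, the top of its support is $\max s$. Hence $x$ and $\tilde x$ have the same convex hull.

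We claim that $\tilde x(t)=x(\rho t+t_0)$ for some constants $\rho\neq0$ and $t_0$. This is clear if $x$ is constant. Otherwise, by analyticity, it suffices to find a common arc on which the ratio of speeds is constant. There are three cases.

- *The curves do not lie in a line.* The maxima in (c) sweep out a common arc. At these maxima, the ratio of the two second derivatives of $s$ is the squared ratio of speeds. Take $\varphi=e^{\tau s}$ in (9) and let $\tau\to\infty$. Laplace's method recovers $ma^2|\ddot s|^{-1/2}$, or $m|\ddot s|^{1/2}$ if $\alpha=0$, where $m$ is the number of maxima. So the ratio is constant.
- *They lie in a line, and $\alpha$ is zero or not parallel to it.* Choose $\zeta$ with $a=0$ and $s$ nonconstant. The push-forward has density $m|\dot s|$, where $m$ is the number of traversals. So the ratio is constant.
- *They lie in a line parallel to $\alpha\ne0$.* By (10), the quantity $\dot s^2+a^2$ is the same for both geodesics at each point of the segment. At an endpoint this gives $a^2=\tilde a^2$. So the speeds agree.

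Both curves are periodic, so the claim and (9) give

$$\int\varphi(s)(\dot s^2-a^2)\,dt=\int\varphi(s)(\rho^2\dot s^2-\tilde a^2)\,dt$$

for all $\varphi$. Concentrating $\varphi$ at the maximum of $s$ gives $a^2=\tilde a^2$. Then $\rho^2=1$, unless $x$ is constant. Now apply (a). ∎

### 5.4 Condition (G1)

Failure of (G1) is a finite union of rank conditions on the fixed points of the time-one geodesic flow. By Lemma 2, it suffices to exclude an analytic family $\gamma_w$ of closed geodesics with nontrivial periodic Jacobi fields. After shrinking the parameter set, we may assume that the nullity is constant. In this subsection all Jacobi fields are periodic.

Fix $w$ and $\gamma=\gamma_w$, and use the chart $\exp_\gamma$ on the space of $H^1$ loops. Let $d$ denote differentiation in the loop, and let $\delta\gamma$ be the derivative of $\gamma_w$ in the direction $v$. Differentiating $dE_w(\gamma_w)=0$ gives

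$$d\Psi(v)+d^2E[\delta\gamma,\cdot\,]=0 .\tag{11}$$

In particular, $d\Psi(v)[J]=0$ for every Jacobi field $J$ and every $v$.

**Lemma 4.** *Every $\Gamma$-invariant Jacobi field $J$ along this geodesic is trivial.*

*Proof.* The subtorus fixing $x^{-1}(F)$ lies in $\Gamma$, so $J$ is tangent. If $\alpha=0$, then $\Gamma$ contains a conjugation fixing $\gamma$ pointwise, so $\beta=0$.

If $x$ is constant, then so is $X$, and $v'''(\alpha,\alpha,X)+2v''(\alpha,\beta)=0$ for all $v$. This gives $X=\beta=0$.

Suppose $x$ is nonconstant. The identity $d\Psi(v)[J]=0$ reads $\int(p_t(\partial)v)(x(t))\,dt=0$, where

$$p_t(\zeta)=S(\dot s^2-a^2)+2(\dot s\dot S-ab).$$

Take $v$ supported near a generic point of the curve. By (a) and invariance, all passages through this point contribute equally. So the identity holds on a single embedded arc, where we may assume $\dot x_1\ne0$.

Divide to write $p=(\partial_t+\dot s)r+p^\perp$, with $r$ polynomial in $\zeta$ and $p^\perp$ independent of $\zeta_1$. The first term integrates to zero. The second involves only derivatives transverse to the arc, so $p^\perp=0$. The homogeneous components of $r$ therefore satisfy

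$$\dot sr_2=S(\dot s^2-a^2),\qquad\dot r_2+\dot sr_1=2(\dot s\dot S-ab),\qquad\dot r_1+\dot sr_0=0,\qquad\dot r_0=0.\tag{12}$$

Put $h=S/\dot s$. Eliminating $r$ gives

$$\dot h\,(\dot s^2+a^2)-2ab=\dot s\,(C_0+C_1s),\tag{13}$$

with constants $C_0,C_1$ depending on $\zeta$. By analyticity, this holds for all $t$ as an identity of meromorphic functions.

*Suppose there is a turning point,* say $t=0$. Then $s$ and $S$ are even, and $h$ is odd. The two sides of (13) have opposite parity, so both vanish. If $a=0$, then $\dot h=0$. If $a\ne0$, then $\dot h=2ab/(\dot s^2+a^2)$, and periodicity gives $b=0$. In either case $h$ is constant and odd, hence zero. So $X=0$ and $\beta=0$.

*Suppose there is no turning point.* Then $x$ does not lie in a line. By (12), the linear form $\dot s$ divides $Sa^2$, and if $\alpha=0$ it divides $S\ddot s$. In both cases $X=h\dot x$, with $h$ analytic and independent of $\zeta$.

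Choose $\zeta$ with $a=0$ and $s$ nonconstant. Then $\dot h\dot s=C_0+C_1s$ vanishes at both the maximum and the minimum of $s$, so $\dot h=0$. Integrating (13) over a period now gives $ab=0$ for all $\zeta$. Hence $\beta=0$, and (d) applies. ∎

We next derive a second-order identity. Constant nullity implies, for every Jacobi field $J$,

$$d^2\Psi(v)[J,J]+d^3E[J,J,\delta\gamma]=0 .$$

Let $J_1,\dots,J_m$ be an $L^2$-orthonormal basis of a $\Gamma$-invariant space of Jacobi fields. The functional $\Theta=\sum_i d^3E[J_i,J_i,\cdot\,]$ is $\Gamma$-invariant. It vanishes on trivial fields, because the nullity is constant along the $\mathsf G$-orbit. By averaging and Lemma 4, it vanishes on all Jacobi fields.

Hence $\Theta=-d^2E[Y,\cdot\,]$ for some smooth field $Y$, and (11) gives $\Theta(\delta\gamma)=d\Psi(v)[Y]$. With $c_{i,\varepsilon}=\exp_\gamma(\varepsilon J_i+\varepsilon^2Y/2m)$, we obtain

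$$\sum_i\frac{d^2}{d\varepsilon^2}\Big|_{\varepsilon=0}\Psi_{c_{i,\varepsilon}}(v)=0\qquad\text{for all smooth }v.\tag{14}$$

We apply (14) three times. By a *local mean* we mean the average against $e^{\tau s}dt$ near a nondegenerate global maximum of $s$, as $\tau\to\infty$.

**First, there are no normal Jacobi fields.** Otherwise let the $J_i$ be a basis of them. Choose a facet $\{\ell=0\}\supset F$ such that the components $J_i^\perp$ normal to its preimage are not all zero. To second order in $\varepsilon$, the sums over $i$ of $\ell$ and of $d\ell(\alpha)$ along $c_{i,\varepsilon}$ are $\varepsilon^2R$ and $\varepsilon^2\sigma$, where

$$R=\tfrac12\sum|J_i^\perp|^2,\qquad\sigma=\sum g\big(\nabla_tJ_i^\perp,\sqrt{-1}\,J_i^\perp\big).$$

The $J_i^\perp$ are Jacobi fields. So wherever $R=0$ we have $\ddot R>0$ and $\sigma=0$. Taking $v=\ell e^{\tau s}$ in (14) gives

$$\int e^{\tau s}\big[\tau R(\dot s^2-a^2)+2\dot s\dot R-2a\sigma\big]dt=0 .$$

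If $x$ is constant, this fails for $a\neq0$ and large $\tau$. Otherwise choose $s$ Morse. The local mean of the bracket has the following leading term.

| | $R>0$ at the maximum | $R=0$ at the maximum |
|---|---|---|
| $a\ne0$ | $-\tau a^2R$ | $a^2\ddot R/(2\ddot s)$ |
| $a=0$ | $-\ddot sR$ | $-\ddot R/(2\tau)$ |

Each entry is nonzero and has a fixed sign, and the two entries in each row have different orders. So the contributions of different maxima cannot cancel. This is a contradiction.

**Second, every Jacobi field has $\beta=0$.** Each element of $\Gamma$ multiplies $\alpha$ and $\beta$ by the same sign. If $\alpha\ne0$, this sign is $+1$. Then $\beta$ is unchanged by averaging, and it vanishes by Lemma 4.

Suppose $\alpha=0$ and some field has $\beta\ne0$. Its odd part under the conjugation fixing $\gamma$ has the same $\beta$, and has $X=0$. The corresponding variation $\vartheta$ of $\theta$ is periodic and meromorphic, with $\dot\vartheta=G\beta$. If $G\beta$ had no pole, we would get $\int G(\beta,\beta)\,dt=0$, which is impossible. So some facet function $\ell$ has $d\ell(\beta)\ne0$ and vanishes somewhere on $\gamma$, but not identically. Its zeros are nondegenerate minima.

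Apply (14) to the space of Jacobi fields with $X=0$, taking $v=e^{-\tau\ell}$. Let $R$ be the coefficient of $\varepsilon^2$ in $\sum_i\ell(c_{i,\varepsilon})$. We obtain

$$\int e^{-\tau\ell}\Big[-\tau R\dot\ell^2+2\dot\ell\dot R-\sum_id\ell(\beta_i)^2\Big]dt=0 .$$

Since $\ell\ge0$ on $M$, we have $R\ge0$ at each zero of $\ell$. There the local mean of the bracket tends to $-R\ddot\ell-\sum_i d\ell(\beta_i)^2<0$. This is again a contradiction.

**Third, every Jacobi field has $X$ proportional to $\dot x$.** Apply (14) to the space of all Jacobi fields.

Suppose $x$ lies in a line or is constant. Take any $\zeta$ for which $s$ is a constant $s_0$. If $a\ne0$, the choice $\varphi=(s-s_0)^2$ in (9) gives $\sum\int S_i^2\,dt=0$. If $a=0$, the choice $\varphi=1$ shows that each $S_i$ is constant. It is then unchanged by averaging, so it vanishes by Lemma 4. Thus $\zeta\cdot X_i=0$ for all such $\zeta$, as required.

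Otherwise take $\zeta$ in the open set of (c), and $\varphi=e^{\tau s}$. Then (14) becomes

$$\int e^{\tau s}\Big[\tau^2(\dot s^2-a^2)\sum S_i^2+O\big(1+\tau|\dot s|+\tau|a|\big)\Big]dt=0 .$$

The local mean is $-\tau^2a^2\sum S_i^2+o(\tau^2)$ if $a\ne0$. It is $-\tau\ddot s\sum S_i^2+o(\tau)$ if $a=0$. Hence $\zeta\cdot X_i(t(\zeta))=0$. By (c), $X_i$ is proportional to $\dot x$ on an interval.

By (d), all Jacobi fields along $\gamma$ are trivial, contrary to assumption. So (G1) fails only on a thin set.

### 5.5 Condition (G3)

Under (G1), every equator has $f_{qqqq}\ne0$. Otherwise the curvature of its sphere would vanish along it, giving a nontrivial periodic Jacobi field.

Fix an edge and a nonzero rational polynomial in the Taylor coefficients listed in (G3). By Lemma 2, it suffices to exclude an analytic family of equators with $f_{qqqq}\ne0$ on which this polynomial vanishes.

Take one member of such a family. Add to $w$ a small polynomial centred at the equator and having no $q^3$ term. The equator does not move, since it remains a simple zero of $f_{qqq}$. Any finite set of the listed coefficients can be varied freely in this way, so the polynomial cannot vanish identically.

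There are only countably many choices of edge and polynomial. This completes the proof of Theorem B. ∎
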